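\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lb}[1]{\langle#1\rangle}
\DeclareMathOperator{\Per}{Per}

\title[Compactness and sample complexity]{Compactness and the exact sample complexity for sets of bounded Gaussian perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 49Q20, 68Q32; Secondary 41A46, 60G15}
\keywords{Gaussian surface area, compactness, metric entropy, sample complexity, Wiener chaos}

\begin{document}

\begin{abstract}
Given $\Gamma>0$ and $0<\ve<1/2$, we determine the power of $n$ in the number of samples needed to learn a subset of $\R^n$ of Gaussian perimeter at most $\Gamma$ with error $\ve$. Away from a discrete set of values of $\Gamma$, this number and the metric entropy of the class are both comparable to $n^D$. The integer $D$ is given by a one-dimensional variational problem, and it is asymptotic to $\pi\Gamma^2/(2\ve^2)$ as $\ve\to0$. The proof rests on a compactness theorem for sets of bounded perimeter as the dimension tends to infinity.
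\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma=\gamma_n$ be the standard Gaussian measure on $\R^n$. The \emph{Gaussian perimeter} $\Per(E)$ of a set $E$, also called its Gaussian surface area, is the integral of the Gaussian density over its boundary. Its study began with the isoperimetric inequality of Sudakov--Tsirelson \cite{ST74} and Borell \cite{Bor75}. Upper bounds for it are known for convex sets by Ball \cite{Bal93} and Nazarov \cite{Naz03}, and for sublevel sets of polynomials by Kane \cite{Kan11}. Klivans--O'Donnell--Servedio \cite{KOS08} discovered that the perimeter controls how hard it is to reconstruct a set from random points. They showed that a set of perimeter at most $\Gamma$ can be learned with error $\ve$ using $n^{O(\Gamma^2/\ve^2)}$ samples and time, and they obtained $n^{O(\Gamma^2/\ve^4)}$ when the labels are noisy. Their lower bounds come from intersections of half-spaces. These are exponential in $\Gamma^2$, but for fixed $\Gamma$ and $\ve$ they do not grow with $n$. Lower bounds which are powers of $n$ were proved by Diakonikolas--Kane--Pittas--Zarifis \cite{DKPZ21} for statistical query algorithms with noisy labels. These results leave open how many samples are actually needed, and to our knowledge the correct power of $n$ has not been identified.

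In this paper we find that power. We write
\[\mc C_n(\Gamma)=\{E\subset\R^n \text{ Borel}:\ \Per(E)\le\Gamma\}.\]
The \emph{covering number} $\mc N_n(\Gamma,\ve)$ is the least size of a family of Borel sets such that every $E\in\mc C_n(\Gamma)$ satisfies $\gamma(E\triangle H)\le\ve$ for some member $H$. A \emph{learner} sees $s$ independent points of law $\gamma$, together with the values of $\one_E$ at these points, and outputs a Borel set $H$. The \emph{sample complexity} $\mc S_n(\Gamma,\ve)$ is the least $s$ for which some learner, possibly randomized, achieves $\gamma(E\triangle H)\le\ve$ with probability at least $2/3$ for every $E\in\mc C_n(\Gamma)$.

Let $\Phi$ and $\varphi$ be the standard normal distribution function and density, and let $I=\varphi\circ\Phi^{-1}$ be the Gaussian isoperimetric function. For an integer $D\ge1$ and a Lipschitz function $m$ with values in $[0,1]$, put
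\[J_D(m)=\int\sqrt{|\nabla m|^2+D\,I(m)^2}\,d\gamma .\]
For $0<\ve<1/2$, we define the thresholds
\begin{equation}\label{E:Psi}
\Psi_D(\ve)=\inf\Big\{J_D(m):\ m:\R\to[0,\tfrac12]\text{ Lipschitz},\ \int m\,d\gamma_1\ge\ve\Big\}.
\end{equation}
By Lemma \ref{L:Psi} they increase strictly with $D$, starting from $\Psi_1(\ve)=I(\ve)$, and
\begin{equation}\label{E:Psi bounds}
\ve\sqrt{2D/\pi}\ \le\ \Psi_D(\ve)\ \le\ \ve\sqrt{2D/\pi}+\tfrac12I(2\ve).
\end{equation}
If $\Gamma\le I(\ve)$, the isoperimetric inequality puts every $E\in\mc C_n(\Gamma)$ within $\ve$ of $\emptyset$ or $\R^n$. Our first theorem says that each threshold crossed by $\Gamma$ costs exactly one power of $n$.

\begin{theorem}\label{T:main}
Let $D\ge1$ be an integer, $0<\ve<1/2$, and
\[\Psi_D(\ve)<\Gamma<\Psi_{D+1}(\ve).\]
Then there are $c,C>0$, depending only on $\Gamma$ and $\ve$, such that for all large $n$,
\[c\,n^D\le\log\mc N_n(\Gamma,\ve)\le C\,n^D\quad\text{and}\quad c\,n^D\le\mc S_n(\Gamma,\ve)\le C\,n^D .\]
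Moreover:
\begin{enumerate}
\item The lower bound for the number of samples still holds if the learner may choose its points adaptively.
\item The upper bound still holds for agnostic learning. That is, the labels may have any conditional law given the point, and the learner must predict them with error probability at most $\ve$ above the infimum over $\mc C_n(\Gamma)$.
\end{enumerate}
\end{theorem}

The upper bounds come from our second theorem, which describes all sets of bounded perimeter in terms of boundedly many polynomials of the optimal degree.

\begin{theorem}\label{T:structure}
Let $D\ge1$, $0<\ve<1/2$ and $\Gamma<\Psi_{D+1}(\ve)$. Then there are finitely many Lipschitz functions $h_j:\R^{k_j}\to[0,1]$, depending only on $D,\Gamma,\ve$, with the following property. For all large $n$ and every $E\in\mc C_n(\Gamma)$, there are an index $j$ and polynomials $q_1,\dots,q_{k_j}$ on $\R^n$, of degree at most $D$ and of $L^2(\gamma)$ norm at most $2$, such that
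\[\|\one_E-h_j(q_1,\dots,q_{k_j})\|_{L^1(\gamma)}\le\ve .\]
This conclusion is false for every $\Gamma>\Psi_{D+1}(\ve)$.
\end{theorem}

\begin{remark}
The method of \cite{KOS08} approximates $\one_E$ by a single polynomial. Our results go beyond that work in two respects:
\begin{enumerate}[label=(\roman*)]
\item We approximate by a nonlinear function of several polynomials, and this yields the exact exponent rather than an upper bound for its order;
\item We prove a matching lower bound for arbitrary learners. It is explicit, and it gives $n^{\Omega(\Gamma^2/\ve^2)}$ even when $\Gamma$ and $\ve$ vary with $n$ (see Remark \ref{R:uniform}).
\end{enumerate}
On the other hand, we make no claim about running time, and the constant $C$ in Theorem \ref{T:main} is not effective. At a threshold $\Gamma=\Psi_D(\ve)$ with $D\geq2$, monotonicity in $\Gamma$ only places both quantities between $cn^{D-1}$ and $Cn^D$.
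\end{remark}

The exponent has a closed form at both ends of the range of $\ve$. For fixed $\Gamma$, it follows from \eqref{E:Psi bounds} that
\[D=\Big(\frac\pi2+o(1)\Big)\frac{\Gamma^2}{\ve^2}\qquad\text{as }\ve\to0 .\]
The same inequalities give $\Psi_D(\ve)\to\sqrt{D/2\pi}$ as $\ve\to1/2$. Thus, if $2\pi\Gamma^2>1$ is not an integer and $\eta>0$ is small enough, then \emph{weak learning}, with error $\frac12-\eta$, takes $\Theta(n^{\lfloor2\pi\Gamma^2\rfloor})$ samples.

We next recall the earlier structure results closest to ours. In a fixed dimension, $\mc C_n(\Gamma)$ is compact in $L^1(\gamma)$, but this fails in infinite dimensions; see \cite{AMMP10} for the theory of perimeter there. On the discrete cube, Friedgut \cite{Fri98} proved that a set of bounded edge boundary essentially depends on boundedly many coordinates. Balls show that coordinates, or even linear functions, do not suffice in Gauss space. For polynomials, Nualart--Peccati \cite{NP05} and Nualart--Ortiz-Latorre \cite{NO08} characterized the asymptotically Gaussian sequences in a Wiener chaos, through contractions and through the length of the gradient. Kane \cite{Kan17} and De--Servedio \cite{DS14} decomposed an arbitrary polynomial into boundedly many well-behaved ones; in \cite{DS14} these are nearly jointly Gaussian. Claims A--C in Section \ref{S:compactness} are a qualitative form of these results, and the ideas there are due to those authors.

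\vspace{1em}
We now outline the proofs. The main new ingredient is that the perimeter survives this decomposition, and that it remembers the degree of each piece. Let $\gamma_\infty$ be the product Gaussian measure on $\R^\N$. For a vector field $X$ on $\R^k$, write $\delta X=z\cdot X-\operatorname{div}X$. Given positive integers $\mathbf d=(d_1,d_2,\dots)$, the \emph{weighted perimeter} of $F\subset\R^\N$ is
\[\Per_{\mathbf d}(F)=\sup\Big\{\int_F\delta X\,d\gamma_\infty:\ k\in\N,\ X\in C^1_b(\R^k;\R^k),\ \sum_{a=1}^k\frac{X_a^2}{d_a}\le1\Big\}.\]
For a smooth set with unit normal $\nu$, this is the Gaussian integral of $(\sum d_a\nu_a^2)^{1/2}$ over the boundary. We denote by $\mc H_j(\R^n)$ the span of the Hermite polynomials of degree exactly $j$.

\begin{theorem}\label{T:compactness}
Let $n_i\to\infty$ and $E_i\in\mc C_{n_i}(\Gamma)$. Along a subsequence, there are positive integers $d_a$, polynomials $u_i^a\in\mc H_{d_a}(\R^{n_i})$ for $a\in\N$, and a Borel set $F\subset\R^\N$ such that:
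\begin{enumerate}
\item For every $k$, the vector $(u^1_i,\dots,u^k_i)$ converges to $\gamma_k$ in law and in all moments.
\item For every continuous $h:\R^k\to\R$ of polynomial growth and $p\in\{1,2\}$,
\[\|\one_{E_i}-h(u_i^1,\dots,u_i^k)\|_{L^p(\gamma_{n_i})}\to\|\one_F-h\|_{L^p(\gamma_\infty)} .\]
\item $\Per_{\mathbf d}(F)\le\Gamma$.
\end{enumerate}
\end{theorem}

A simple example is the ball $\{|x|^2\le n\}$. It equals $\{u\le0\}$ for $u=(|x|^2-n)/\sqrt{2n}$, and $|\nabla u|^2\to2$. The limit is a half-space in a variable of degree two, and the perimeter tends to $\sqrt2$ times that of a half-space.

To deduce Theorem \ref{T:structure}, we average $\one_F$ over all variables of degree greater than $D$ and call the result $m$. The isoperimetric inequality in those variables shows, roughly, that $J_{D+1}(m)\le\Per_{\mathbf d}(F)$. The error made by ignoring them is $\int\min(m,1-m)$. This is the origin of \eqref{E:Psi}.

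The second ingredient shows that nothing is lost in this argument. Given $m$, we consider the sets $\{q(y)<\Phi^{-1}(m(x))\}$, where $q$ is a random $D$-linear form on a product of spheres. Their expected perimeter is at most $J_D(m)+o(1)$, and a fixed set is close to only an $e^{-cn^D}$ fraction of them.

\vspace{1em}
Section \ref{S:preliminaries} contains the standard facts that we use and the properties of $\Psi_D$. We prove Theorem \ref{T:compactness} in Section \ref{S:compactness}, and the approximation in Theorem \ref{T:structure} in Section \ref{S:approximation}. In Section \ref{S:existence} we construct the random sets and finish the proofs of both main theorems. A rearrangement inequality is left to the Appendix.

\section{Preliminaries}\label{S:preliminaries}

Integrals and norms $\|\cdot\|_p$ are taken with respect to the standard Gaussian measure of the relevant dimension.

\subsection{Perimeter and the Ornstein--Uhlenbeck semigroup}
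For a Borel set $E\subset\R^n$, we use the definition
\[\Per(E)=\sup\Big\{\int_E\delta X:\ X\in C_c^1(\R^n;\R^n),\ |X|\le1\Big\}.\]
Since $\int f\,\delta X=\int\nabla f\cdot X$, we have
\begin{equation}\label{E:lsc}
\Per(E)\le\liminf_j\int|\nabla f_j|\quad\text{if } f_j\in W^{1,1}_{\rm loc}\text{ and } \|f_j-\one_E\|_1\to0 .
\end{equation}
The surface area in \cite{KOS08} is a Minkowski content. It is at least $\Per(E)$, and the two agree for bounded smooth sets. Such sets approximate any set of finite perimeter in measure and in perimeter, so the choice of definition does not affect the exponents.

Let $L=\Delta-x\cdot\nabla$ and $P_t=e^{tL}$. Then $\nabla P_t=e^{-t}P_t\nabla$, and by duality $P_t\delta=e^{-t}\delta P_t$. If $0\le f\le1$, then $P_tf$ is smooth and $|\nabla P_tf|\le(e^{2t}-1)^{-1/2}$. We will use the following estimates of Ledoux \cite{Led94} (see \cite{AMMP10} for general sets of finite perimeter):
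\begin{equation}\label{E:Ledoux}
\int|\nabla P_t\one_E|\le\Per(E),\qquad\|\one_E-P_t\one_E\|_2^2\le\|\one_E-P_t\one_E\|_1\le2\sqrt t\,\Per(E).
\end{equation}

\subsection{Isoperimetry and concentration}
The function $I$ is concave on $[0,1]$ and symmetric about $1/2$, with $I(0)=0$ and $I(1/2)=(2\pi)^{-1/2}$.

\begin{theorem}(\cite{Bob97})\label{T:Bobkov}
Every Lipschitz function $G:\R^k\to[0,1]$ satisfies
\[I\Big(\int G\Big)\le\int\sqrt{I(G)^2+|\nabla G|^2}.\]
\end{theorem}

We also need the classical forms of this inequality \cite{ST74,Bor75}. First, $\Per(E)\ge I(\gamma(E))$. Second, if $\gamma(E)\ge\Phi(s)$, then the $r$-neighborhood of $E$ has measure at least $\Phi(s+r)$. Finally, a $\Lambda$-Lipschitz function $Z$ of a standard Gaussian vector satisfies
\begin{equation}\label{E:concentration}
\mathbb P(Z\le\mathbb EZ-s)\le e^{-s^2/(2\Lambda^2)}\qquad\text{for all }s>0.
\end{equation}

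\subsection{Wiener chaos}
The facts in this subsection can be found in \cite[Chapter 2]{NP12}. The spaces $\mc H_j(\R^n)$ are orthogonal and span $L^2(\gamma)$, and $L=-j$ on $\mc H_j(\R^n)$. Each element of $\mc H_j(\R^n)$ is the multiple Wiener integral $W_j(T)$ of a symmetric tensor $T\in(\R^n)^{\otimes j}$, and $\int W_j(T)W_j(S)=j!\lb{T,S}$. For a non-symmetric tensor, $W_j$ is applied to its symmetrization. If $\otimes_r$ denotes the contraction of $r$ pairs of indices, then for symmetric $T$ and $S$,
\begin{equation}\label{E:product}
W_j(T)W_l(S)=\sum_{r=0}^{\min(j,l)}r!\binom jr\binom lrW_{j+l-2r}(T\otimes_rS).
\end{equation}
Since $2\nabla p\cdot\nabla q=L(pq)-pLq-qLp$, this gives
\begin{equation}\label{E:gradient}
\nabla W_j(T)\cdot\nabla W_l(S)=\sum_{r=1}^{\min(j,l)}r\,r!\binom jr\binom lrW_{j+l-2r}(T\otimes_rS).
\end{equation}
As $|T\otimes_rS|\le|T||S|$, polynomials $p,q$ of degree at most $j$ satisfy
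\begin{equation}\label{E:bilinear}
\|pq\|_2+\|\nabla p\cdot\nabla q\|_2\le C_j\|p\|_2\|q\|_2,
\end{equation}
with $C_j$ independent of $n$.

\subsection{The thresholds}

\begin{lemma}\label{L:Psi}
The function $\Psi_D$ is nondecreasing and continuous on $(0,1/2)$, and the infimum in \eqref{E:Psi} may be restricted to functions with $\inf m>0$. Moreover, \eqref{E:Psi bounds} holds, $\Psi_1(\ve)=I(\ve)$, and $\Psi_{D+1}(\ve)^2\ge\Psi_D(\ve)^2+2\ve^2/\pi$.
\end{lemma}

\begin{proof}
Monotonicity is clear. Let $m$ be admissible in \eqref{E:Psi}, and put $m_s=(1-s)m+s/2$ for $0<s<1$. Then $s/2\le m_s\le1/2$ and $|m_s'|\le|m'|$. Also $0\le m_s-m\le s/2$, so $I(m_s)\le I(m)+I(s/2)$ by concavity. Hence
\[J_D(m_s)\le J_D(m)+\sqrt D\,I(s/2),\qquad\int m_s\ge\ve+s(\tfrac12-\ve).\]
This proves the continuity, and it allows us to assume $\inf m>0$.

Concavity also gives $I(m)\ge\sqrt{2/\pi}\,m$, which implies the first inequality in \eqref{E:Psi bounds}. Together with Minkowski's inequality $J_{D+1}(m)^2\ge J_D(m)^2+(\int I(m))^2$, it implies the last assertion. For the second inequality in \eqref{E:Psi bounds}, let $m=1/2$ on a half-line of measure $2\ve$, and let $m$ decrease linearly to $0$ on an adjacent interval. Now use $J_D(m)\le\int|m'|+\sqrt D\int I(m)$ and shrink the interval. Finally, $\Psi_1(\ve)\ge I(\ve)$ by Theorem \ref{T:Bobkov}, and $m\equiv\ve$ gives equality.
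\end{proof}

\section{Compactness}\label{S:compactness}

Here we prove Theorem \ref{T:compactness}. We use an ultrafilter in order to treat all sequences of polynomials at once, and we return to an ordinary subsequence in Step 2.

\begin{proof}[Proof of Theorem \ref{T:compactness}]
Write $f_i=\one_{E_i}$ and fix a free ultrafilter $\mc U$ on $\N$.

\vspace{1em}
\textbf{Step 1}: \emph{The limit algebra}.

Let $H_j$ be the space of sequences $p=(p_i)$ with $p_i\in\mc H_j(\R^{n_i})$ and $\sup_i\|p_i\|_2<\infty$, modulo those with $\lim_{\mc U}\|p_i\|_2=0$. We give it the inner product $\lb{p,q}=\lim_{\mc U}\int p_iq_i$. Being an ultraproduct of Hilbert spaces, $H_j$ is a Hilbert space. So is
\[\mc P_j=H_0\oplus\dots\oplus H_j .\]
By \eqref{E:bilinear}, the termwise operations $pq$ and $\nabla p\cdot\nabla q$ are bounded bilinear maps $\mc P_j\times\mc P_l\to\mc P_{j+l}$. For $j\ge1$, define
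\[R_j=\{u\in H_j:\ \lb{u,pq}=0\text{ for all }p\in H_r,\ q\in H_{j-r},\ 1\le r\le j-1\}.\]
In particular $R_1=H_1$, which is infinite dimensional because $n_i\to\infty$.

\vspace{0.3cm}
\textit{Claim A: if $u\in R_j$ and $v\in R_l$, then $\nabla u\cdot\nabla v$ is the constant $j\lb{u,v}$.}

\begin{proof}[Proof of Claim A]
Since $\lb{u,v}=0$ for $l\ne j$, the statement is symmetric and we may assume $l\le j$. Write $u_i=W_j(T_i)$ and $v_i=W_l(S_i)$ with symmetric tensors. Fix $r$ with $1\le r\le\min(l,j-1)$. Let $\sigma_i$ be the operator norm of $T_i$, viewed as a linear map $(\R^{n_i})^{\otimes r}\to(\R^{n_i})^{\otimes(j-r)}$. There are unit tensors $A_i,B_i$ with $\sigma_i=\lb{T_i,A_i\otimes B_i}$. By \eqref{E:product} and the symmetry of $T_i$,
\[j!\,\sigma_i=\int u_i\,W_r(A_i)\,W_{j-r}(B_i).\]
Since $u\in R_j$, we get $\lim_{\mc U}\sigma_i=0$. As $|T_i\otimes_rS_i|\le\sigma_i|S_i|$, the term of index $r$ in \eqref{E:gradient} vanishes in the limit. The only other possible term has $r=j=l$, and it equals $j\int u_iv_i$.
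\end{proof}

\textit{Claim B: if $u^a\in R_{d_a}$, $1\le a\le k$, are orthonormal and $u=(u^1,\dots,u^k)$, then $\lb{Q(u),1}=\int Q\,d\gamma_k$ for every polynomial $Q$.}

\begin{proof}[Proof of Claim B]
We integrate by parts, using $Lu_i^a=-d_au^a_i$, and then apply Claim A:
\[d_a\lb{u^aQ(u),1}=\sum_b\lb{\partial_bQ(u),\nabla u^a\cdot\nabla u^b}=d_a\lb{\partial_aQ(u),1}.\]
These identities determine all moments by induction on the degree. The measure $\gamma_k$ satisfies the same identities.
\end{proof}

Let $\mc B_j\subset\mc P_j$ be the span of $1$ and of all products $v^1\cdots v^k$ with $v^a\in R_{l_a}$ and $l_1+\dots+l_k\le j$.

\vspace{0.3cm}
\textit{Claim C: $\mc B_j$ is dense in $\mc P_j$.}

\begin{proof}[Proof of Claim C]
We use induction on $j$, the case $j=0$ being trivial. Suppose $w\in\mc P_j$ is orthogonal to $\mc B_j$. By induction it is orthogonal to $\mc P_{j-1}$, so $w\in H_j$. Let $p\in H_r$ and $q\in H_{j-r}$ with $1\le r\le j-1$. By induction and the continuity of the product, $pq$ lies in the closure of $\mc B_r\mc B_{j-r}\subset\mc B_j$. Hence $\lb{w,pq}=0$. Thus $w\in R_j\subset\mc B_j$, and so $w=0$.
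\end{proof}

\textbf{Step 2}: \emph{The limit set}.

Let $\Pi_j$ be the orthogonal projection onto polynomials of degree at most $j$. By \eqref{E:Ledoux}, for all $t>0$,
\[\|f_i-\Pi_jf_i\|_2\le\|f_i-\Pi_jP_tf_i\|_2\le(2\sqrt t\,\Gamma)^{1/2}+e^{-jt}.\]
So for each $\ell\in\N$ there is $j$ such that $\|f_i-\Pi_jf_i\|_2\le1/\ell$ for all $i$. By Claim C, there is $b_\ell\in\mc B_j$ within distance $1/\ell$ of $(\Pi_jf_i)_i\in\mc P_j$.

Only countably many elements of each $R_l$ occur in $b_1,b_2,\dots$. We add to them an infinite orthonormal sequence in $R_1$, and apply the Gram--Schmidt process in each $R_l$. This gives an orthonormal sequence $u^a\in R_{d_a}$, $a\in\N$, such that $b_\ell=Q_\ell(u^1,u^2,\dots)$ for a polynomial $Q_\ell$ in finitely many variables. Choose representatives $(u^a_i)_i$, and write $u_i=(u_i^1,u_i^2,\dots)$.

Only countably many limits along $\mc U$ are needed from now on, so a diagonal argument realizes all of them along one subsequence. On this subsequence, Claims A and B give
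\begin{equation}\label{E:orthogonal gradients}
\|\nabla u_i^a\cdot\nabla u_i^b-d_a\delta_{ab}\|_2\to0,
\end{equation}
as well as the convergence of all joint moments of $u_i$ to those of $\gamma_\infty$. The Gaussian law is determined by its moments, so (1) follows. We also have
\begin{equation}\label{E:Q}
\lim_{i\to\infty}\|f_i-Q_\ell(u_i)\|_2\le2/\ell .
\end{equation}

By (1), $\int g(u_i)\to\int g\,d\gamma_\infty$ for each continuous function $g$ of finitely many variables with polynomial growth. Hence \eqref{E:Q} gives
\[\|Q_\ell-Q_{\ell'}\|_2\le2/\ell+2/\ell',\qquad\|\operatorname{dist}(Q_\ell,\{0,1\})\|_2\le2/\ell .\]
Therefore $Q_\ell$ converges in $L^2(\gamma_\infty)$ to the indicator function of a Borel set $F$. For $h$ and $p$ as in (2), we have $\|Q_\ell(u_i)-h(u_i)\|_p\to\|Q_\ell-h\|_p$. Using \eqref{E:Q} and letting $\ell\to\infty$, we obtain (2).

\vspace{1em}
\textbf{Step 3}: \emph{The perimeter of the limit}.

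Let $X\in C^1_b(\R^k;\R^k)$ satisfy $\sum_aX_a^2/d_a\le1$. Consider the vector fields
\[V_i=\sum_{a=1}^k\frac1{d_a}X_a(u_i)\nabla u^a_i\qquad\text{on }\R^{n_i}.\]
Since $\delta\nabla u^a_i=d_au^a_i$, we have
\begin{align*}
\delta V_i&=\sum_aX_a(u_i)u^a_i-\sum_{a,b}\frac1{d_a}\partial_bX_a(u_i)\,\nabla u^a_i\cdot\nabla u^b_i,\\
|V_i|^2&=\sum_{a,b}\frac{X_a(u_i)X_b(u_i)}{d_ad_b}\,\nabla u^a_i\cdot\nabla u^b_i .
\end{align*}
It follows from \eqref{E:orthogonal gradients} that
\[\|\delta V_i-(\delta X)(u_i)\|_2\to0,\qquad\|(|V_i|-1)_+\|_1\to0 .\]
By (1), (2) and polarization, the first limit gives $\int f_i\,\delta V_i\to\int_F\delta X$.

The fields $V_i$ need not be bounded by $1$ on $\partial E_i$, so we test them against $P_tf_i$ instead of $f_i$. By \eqref{E:Ledoux} and the gradient bound for $P_t$,
\begin{align*}
\int f_i\,\delta V_i&=\int\nabla P_tf_i\cdot V_i+\int(f_i-P_tf_i)\,\delta V_i\\
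&\le\Gamma+\frac{\|(|V_i|-1)_+\|_1}{\sqrt{e^{2t}-1}}+(2\sqrt t\,\Gamma)^{1/2}\|\delta V_i\|_2 .
\end{align*}
Letting first $i\to\infty$ and then $t\to0$, we get $\int_F\delta X\le\Gamma$. This is (3).
\end{proof}

\section{Approximation by polynomials of low degree}\label{S:approximation}

We now prove the positive part of Theorem \ref{T:structure}. Its failure above the threshold is shown in Section \ref{SS:main}. We begin with the corresponding statement for limit sets.

\begin{lemma}\label{L:limit}
Suppose that $F\subset\R^\N$ satisfies $\Per_{\mathbf d}(F)\le\Gamma<\Psi_{D+1}(\ve)$. Then there is a Borel set $H$, depending only on finitely many variables $z_a$ with $d_a\le D$, such that $\gamma_\infty(F\triangle H)<\ve$.
\end{lemma}

\begin{proof}
By the continuity of $\Psi_{D+1}$, we can fix $\eta\in(0,\ve)$ with
\begin{equation}\label{E:eta}
\Gamma+\sqrt{D+1}\,I(\eta)<\Psi_{D+1}(\ve-\eta).
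\end{equation}
Let $F_k$ be the conditional expectation of $\one_F$ given $z_1,\dots,z_k$, and set $G=P_tF_k$ on $\R^k$. This function is smooth and Lipschitz, with values in $[0,1]$. We choose $k$ large and $t$ small so that $\|G-\one_F\|_1\le\eta$. The symmetry and concavity of $I$ give
\begin{equation}\label{E:IG}
\int I(G)=\int I(|G-\one_F|)\le I(\eta).
\end{equation}

If $X\in C_c^1(\R^k;\R^k)$ satisfies $\sum X_a^2/d_a\le1$, then so does $P_tX\in C_b^1$, by convexity. Hence
\[\int\nabla G\cdot X=\int F_k\,P_t\delta X=e^{-t}\int_F\delta(P_tX)\le\Gamma .\]
Taking the supremum over $X$, we get $\int(\sum_ad_a(\partial_aG)^2)^{1/2}\le\Gamma$. Write the points of $\R^k$ as $(x,y)$, where $x$ collects the variables with $d_a\le D$ and $y$ the others. Either group may be empty. Then
\begin{equation}\label{E:G}
\int\sqrt{|\nabla_xG|^2+(D+1)|\nabla_yG|^2}\le\Gamma .
\end{equation}

Put $m(x)=\int G(x,y)\,d\gamma(y)$. We differentiate under the integral and apply Theorem \ref{T:Bobkov} in the variable $y$:
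\[|\nabla m|\le\int|\nabla_xG|\,d\gamma(y),\qquad I(m)\le\int|\nabla_yG|\,d\gamma(y)+\int I(G)\,d\gamma(y).\]
By Minkowski's inequality, \eqref{E:IG} and \eqref{E:G},
\[J_{D+1}(m)\le\Gamma+\sqrt{D+1}\,I(\eta).\]
The Lipschitz function $\tilde m=\min(m,1-m)$ takes values in $[0,1/2]$, and $J_{D+1}(\tilde m)=J_{D+1}(m)$. So \eqref{E:eta} and Lemma \ref{L:rearrangement} imply $\int\tilde m<\ve-\eta$.

Now let $H=\{m>1/2\}$, which depends only on $x$. Then
\[\|G-\one_H\|_1=\int_H(1-m)+\int_{H^c}m=\int\tilde m<\ve-\eta .\]
Since $\|G-\one_F\|_1\le\eta$, the lemma follows.
\end{proof}

\begin{proof}[Proof of the approximation in Theorem \ref{T:structure}]
Fix a sequence of Lipschitz functions $h_j:\R^{k_j}\to[0,1]$ such that, for each $k$, those with $k_j=k$ are dense in $L^1(\gamma_k;[0,1])$. We claim that for some $K$, the functions $h_1,\dots,h_K$ have the required property for all $n\ge K$.

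If not, then for each $i$ there are $n_i\ge i$ and $E_i\in\mc C_{n_i}(\Gamma)$ for which none of $h_1,\dots,h_i$ works. We apply Theorem \ref{T:compactness} to this sequence, and Lemma \ref{L:limit} to the limit $F$. By density, there are $j$ and indices $a_1,\dots,a_{k_j}$, all of degree at most $D$, such that
\[\|\one_F-h_j(z_{a_1},\dots,z_{a_{k_j}})\|_1<\ve .\]
Set $q_b=u_i^{a_b}$. For large $i$ in the subsequence, parts (1) and (2) of Theorem \ref{T:compactness} give $\|q_b\|_2\le2$ and $\|\one_{E_i}-h_j(q_1,\dots,q_{k_j})\|_1<\ve$. For $i\ge j$, this contradicts the choice of $E_i$.
\end{proof}

\section{Existence of many sets of small perimeter}\label{S:existence}

\subsection{Random sets}
The lower bounds rest on the following construction, which involves no passage to the limit in $n$.

\begin{theorem}\label{T:lower}
Let $D\ge1$ and $N=\lfloor(n-1)/D\rfloor\ge3$. Let $\ve,\sigma>0$ satisfy $\ve+2\sigma<1/2$, and suppose that for some $\theta\in(0,1)$,
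\[\sqrt{\frac{N-1}{N-2}}\ \Psi_D(\ve+2\sigma)<\theta\,\Gamma .\]
Then there is a random Borel set $E\subset\R^n$ such that:
\begin{enumerate}
\item $\mathbb P(\Per(E)\le\Gamma)\ge1-\theta$.
\item $\mathbb P(\gamma(E\triangle H)\le\ve)\le\exp(-\sigma^4N^D/2)$ for every Borel set $H\subset\R^n$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{L:Psi}, there is a Lipschitz function $m:\R\to[0,1/2]$ with
\[\inf m>0,\qquad\int m\ge\ve+2\sigma,\qquad\sqrt{\frac{N-1}{N-2}}\,J_D(m)\le\theta\,\Gamma .\]
The function $v=\Phi^{-1}\circ m$ is Lipschitz, with $I(m)=\varphi(v)$ and $m'=\varphi(v)v'$.

Write the first $1+DN$ coordinates of $\R^n$ as $(x,y_1,\dots,y_D)$, with $x\in\R$ and $y_b\in\R^N$. Let $T$ be a standard Gaussian vector in $(\R^N)^{\otimes D}$. Off the null set where some $y_b$ vanishes, define
\[\Theta(y)=\frac{y_1}{|y_1|}\otimes\dots\otimes\frac{y_D}{|y_D|},\qquad q_T(y)=\lb{T,\Theta(y)},\qquad w=v(x)-q_T(y).\]
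Our random set is $E=\{w>0\}$. We will use the cutoff functions $\chi_s(t)=\min(t_+/s,1)$.

\vspace{1em}
\textbf{Step 1}: \emph{The expected perimeter}.

This is a computation of Kac--Rice type. Since $|\Theta|=1$, the vector $\Theta$ is orthogonal to its partial derivatives. So for fixed $y$, the variable $q_T(y)$ is standard normal and independent of $\nabla q_T(y)$. Also,
\[\mathbb E|\nabla q_T(y)|^2=|\nabla\Theta|^2=\sum_{b=1}^D\frac{N-1}{|y_b|^2},\qquad\int|\nabla\Theta|^2\,d\gamma=D\,\frac{N-1}{N-2}.\]
The functions $\chi_s(w)$ belong to $W^{1,1}_{\rm loc}$, and they converge pointwise to $\one_E$ as $s\to0$. By independence and Jensen's inequality,
\[\mathbb E\int|\nabla\chi_s(w)|\le\int\frac{\Phi(v)-\Phi(v-s)}{s}\sqrt{(v')^2+D\,\frac{N-1}{N-2}}\ d\gamma_1 .\]
We let $s\to0$ and use \eqref{E:lsc} and Fatou's lemma to get
\[\mathbb E\Per(E)\le\sqrt{\frac{N-1}{N-2}}\,J_D(m)\le\theta\,\Gamma .\]
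Markov's inequality now gives (1).

\vspace{1em}
\textbf{Step 2}: \emph{The distance to a fixed set}.

Given $H$, define
\[Z(T)=\int_H\chi_\sigma(-w)+\int_{H^c}\chi_\sigma(w).\]
Then $Z(T)\le\gamma(E\triangle H)$. Since $\Phi$ is $1$-Lipschitz and $m\le1/2$, at each point we have
\[\mathbb E\chi_\sigma(w)\ge\Phi(v-\sigma)\ge m-\sigma,\qquad\mathbb E\chi_\sigma(-w)\ge1-\Phi(v+\sigma)\ge m-\sigma .\]
Hence $\mathbb EZ\ge\ve+\sigma$.

Under $\gamma$, the vectors $y_b/|y_b|$ are independent, with covariance $N^{-1}\mathrm{Id}$. Thus $\|q_T\|_2=N^{-D/2}|T|$, and
\[|Z(T)-Z(T')|\le\sigma^{-1}\|q_{T-T'}\|_1\le\sigma^{-1}N^{-D/2}|T-T'| .\]
By \eqref{E:concentration}, $\mathbb P(Z\le\ve)\le\exp(-\sigma^4N^D/2)$, which gives (2).
\end{proof}

\subsection{Proofs of the main theorems}\label{SS:main}
We first record how the approximation in Theorem \ref{T:structure} bounds the covering number.

\begin{lemma}\label{L:net}
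Suppose that the conclusion of Theorem \ref{T:structure} holds for $D$, $\Gamma$ and $\ve$. Then for every $r\in\N$ there is $C$ such that $\log\mc N_n(\Gamma,\ve+2/r)\le Cn^D$ for all large $n$.
\end{lemma}

\begin{proof}
Let $K$ bound the number of the functions $h_j$, their Lipschitz constants, and the integers $k_j$. The polynomials of degree at most $D$ form a space of dimension $M=\binom{n+D}D$. For $\rho=1/(rK^2)$, the $L^2$ ball of radius $2$ in this space has a $\rho$-net with at most $(1+4/\rho)^M$ elements. Replacing each $q_b$ by a nearby point of the net changes $h_j(q_1,\dots,q_{k_j})$ by at most $1/r$ in $L^1$. So there is a family of at most $K(1+4/\rho)^{KM}$ functions $g:\R^n\to[0,1]$ such that each $\one_E$, $E\in\mc C_n(\Gamma)$, is within $\ve+1/r$ of one of them.

The function $\bar g=\frac1r\sum_{l=1}^r\one_{\{g\ge l/r\}}$ satisfies $|g-\bar g|\le1/r$. Since $\one_E$ takes only the values $0$ and $1$,
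\[\|\one_E-\bar g\|_1=\frac1r\sum_{l=1}^r\gamma\big(E\triangle\{g\ge l/r\}\big).\]
Hence one of the sets $\{g\ge l/r\}$ is within $\ve+2/r$ of $E$. There are at most $rK(1+4/\rho)^{KM}$ such sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
\emph{The lower bounds.} Here we only use $\Gamma>\Psi_D(\ve)$. By the continuity of $\Psi_D$, there are $\sigma$ and $\theta$ for which Theorem \ref{T:lower} applies for all large $n$. A union bound over the members of a covering family gives
\begin{equation}\label{E:N lower}
\mc N_n(\Gamma,\ve)\ge(1-\theta)\exp(\sigma^4N^D/2).
\end{equation}

Now consider a learner which sees $s$ values of $\one_E$, at random or adaptively chosen points. We run it on the random set $E$ of Theorem \ref{T:lower}. It succeeds with probability at least $\frac23(1-\theta)$. Condition on the random points and on the internal randomness of the learner, which are independent of $E$. The output is then a function of $s$ bits, so it takes at most $2^s$ values. Therefore
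\begin{equation}\label{E:S lower}
2^s\ge\tfrac23(1-\theta)\exp(\sigma^4N^D/2).
\end{equation}
Since $N=\lfloor(n-1)/D\rfloor$, both lower bounds follow.

\emph{The upper bounds.} Choose $r\in\N$ with $3/r<\ve$ and $\Gamma<\Psi_{D+1}(\ve-3/r)$. By Theorem \ref{T:structure} and Lemma \ref{L:net}, for large $n$ there is a family $\mc F$ of sets with $\log|\mc F|\le Cn^D$ such that every $E\in\mc C_n(\Gamma)$ is within $\ve-1/r$ of a member of $\mc F$. This bounds $\mc N_n(\Gamma,\ve)$.

Let the labels have any conditional law, and write $\operatorname{err}(H)$ for the probability that $\one_H$ differs from the label. Then $|\operatorname{err}(H)-\operatorname{err}(E)|\le\gamma(E\triangle H)$. The learner takes $s=\lceil2r^2\log(6|\mc F|)\rceil$ samples and outputs the set $\hat H\in\mc F$ with the least empirical error. By Hoeffding's inequality, with probability at least $2/3$ all the empirical errors on $\mc F$ are within $1/(2r)$ of the true ones. In that event,
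\[\operatorname{err}(\hat H)\le\min_{H\in\mc F}\operatorname{err}(H)+\frac1r\le\inf_{E\in\mc C_n(\Gamma)}\operatorname{err}(E)+\ve .\]
When the labels are the values of $\one_E$ for some $E\in\mc C_n(\Gamma)$, this says that $\gamma(E\triangle\hat H)\le\ve$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T:structure}]
Let $\Gamma>\Psi_{D+1}(\ve)$, and choose $r$ so large that $\ve+2/r<1/2$ and $\Gamma>\Psi_{D+1}(\ve+2/r)$. Then \eqref{E:N lower}, with $D+1$ in place of $D$, gives $\log\mc N_n(\Gamma,\ve+2/r)\ge cn^{D+1}$ for large $n$. By Lemma \ref{L:net}, the approximation cannot hold.
\end{proof}

\begin{remark}\label{R:uniform}
Let $\Gamma\ge1$, $\ve<1/4$ and $D=\lfloor\Gamma^2/(25\ve^2)\rfloor$, and assume $1\le D\le(n-1)/3$. By \eqref{E:Psi bounds}, $\Psi_D(2\ve)\le0.52\,\Gamma$. So Theorem \ref{T:lower} applies with $\sigma=\ve/2$ and $\theta=3/4$, and \eqref{E:S lower} gives
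\[\mc S_n(\Gamma,\ve)\ge\frac{\ve^4}{32}\Big\lfloor\frac{n-1}D\Big\rfloor^D-3 .\]
Thus, for any fixed $c>0$, the order $\Gamma^2/\ve^2$ of the exponent in the noiseless bound of \cite{KOS08} is optimal for these parameters as long as $\Gamma/\ve\le n^{1/2-c}$.
\end{remark}

\section{Appendix: a rearrangement inequality}

In Lemma \ref{L:limit} we used that the infimum in \eqref{E:Psi} does not decrease when functions of several variables are allowed. This is a case of Gaussian symmetrization, due to Ehrhard \cite{Ehr84}. We give the short argument.

\begin{lemma}\label{L:rearrangement}
If $m:\R^k\to[0,1/2]$ is Lipschitz and $\int m\ge\ve$, then $J_D(m)\ge\Psi_D(\ve)$.
\end{lemma}

\begin{proof}
The function $m^*(s)=\inf\{t:\gamma_k(m\le t)\ge\Phi(s)\}$ is nondecreasing on $\R$, and its law under $\gamma_1$ is the law of $m$. Let $\Lambda$ be the Lipschitz constant of $m$. The set $\{m\le t+\Lambda r\}$ contains the $r$-neighborhood of $\{m\le t\}$, so the isoperimetric inequality gives $m^*(s+r)\le m^*(s)+\Lambda r$. Thus $m^*$ is admissible in \eqref{E:Psi}.

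The superlevel sets of $m^*$ are half-lines. For every Borel set $A\subset\R$, the coarea formula and the isoperimetric inequality give
\[\int_{\{m\in A\}}|\nabla m|=\int_A\Per(\{m>t\})\,dt\ge\int_AI\big(\gamma_k(m>t)\big)\,dt=\int_{\{m^*\in A\}}(m^*)' .\]
The function $m^*$ is injective outside countably many intervals on which it is constant. Hence $(m^*)'=g(m^*)$ almost everywhere, for some Borel function $g\ge0$. The inequality above then says that the conditional expectation of $|\nabla m|$ given $m$ is at least $g(m)$. By the conditional Jensen inequality,
\[J_D(m)\ge\int\sqrt{g(m)^2+D\,I(m)^2}=J_D(m^*)\ge\Psi_D(\ve).\qedhere\]
\end{proof}

\end{document}
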